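\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\newtheorem{ex}[lem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\HH}{\mathbb H}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\setlist[enumerate]{label=(\roman*)}

\title{\textbf{Space-like graphs in rough and anisotropic media:\\ Schauder estimates and a Bernstein theorem}}
\author{Claude}
\date{Autonomous unpublished manuscript}

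\begin{document}
\maketitle

\begin{abstract}
\noindent We develop a regularity theory for space-like graphs in Minkowski space that uses no differential identity for the tilt function. Every solution of an equation of maximal surface type, for instance every minimiser of an elliptic anisotropic area, satisfies $|D^2u|\le C/\dist(\cdot,\del\Omega)$, however close its graph is to being null. Hence the Bernstein theorem of Calabi and Cheng--Yau holds for all these equations, in every dimension. We then prove a Lorentzian counterpart of the regularity theorem for almost minimisers. It gives sharp Schauder estimates for the Born--Infeld equation with a H\"older coefficient and a charge that is the divergence of a H\"older field. As an application, we solve the capillary problem with such data on any bounded convex domain.
\end{abstract}

\section{Introduction}

\subsection*{The problem}

Let $\Omega\subseteq\R^m$ be open, $m\ge2$. A locally Lipschitz function $u$ is \emph{weakly space-like} if $|Du|\le1$ a.e., and \emph{strictly space-like} if it is $C^1$ and $|Du|<1$. We write $W_u\doteq\sqrt{1-|Du|^2}$ and call $w_u\doteq1/W_u$ the \emph{tilt function}. Our model problem is
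\begin{equation}\label{eq:BI}
-\div(\kappa\,w_uDu)=-\div P\quad\text{in }\Omega,\qquad -(\kappa\,w_uDu-P)\cdot n=\psi\quad\text{on }\del\Omega,
\end{equation}
where $n$ is the exterior normal. For $\kappa=1$ it prescribes the mean curvature of the graph of $u$ in Minkowski space $\R^{m,1}$ and its contact angle with the cylinder over $\del\Omega$. In Born--Infeld electrostatics $u$ is the potential, $\kappa>0$ the permittivity and $\rho=-\div P$ the charge. Formally, \eqref{eq:BI} is the Euler--Lagrange equation of
\begin{equation}\label{eq:I}
I(u)\doteq-\int_\Omega(\kappa W_u+P\cdot Du)\,dx+\int_{\del\Omega}\psi u .
\end{equation}
Minimisers are easy to find, but they solve \eqref{eq:BI} only if the tilt can be controlled. The basic obstruction is a \emph{light segment}, a segment $\overline{xy}\subset\Omega$ with $|u(x)-u(y)|=|x-y|>0$. A \emph{light chord} is a connected component of the intersection of a line with $\Omega$ all of whose subsegments are light. We denote by $K_u$ the union of the light chords.

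For $\kappa=1$ and bounded $\rho$, Bartnik and Simon \cite{BS} proved that every light segment of a minimiser lies in a light chord (\emph{anti-peeling}), and that the minimiser is strictly space-like off $K_u$. Smooth curved spacetimes were treated in \cite{Ger,Bar}. Much recent work lowers the integrability of $\rho$, see \cite{BdAP,Haa,BI,BIMM}. The sharpest results are those of De Filippis and Mingione \cite{DM}. For $m\ge3$ they prove anti-peeling when $\rho$ is in the Lorentz space $L(m-1,s)$, $s<\infty$, and bounds for the tilt when $\rho\in L(m,1)$. The capillary problem was studied by Maniscalco \cite{Man1,Man2}. In \cite{Man2} it is solved on a ball, and light segments are excluded on convex domains for data in $L^{m-1}$.

The tilt bounds in these works come from identities satisfied by the area functional, such as the Jacobi equation for $w_u$ and the monotonicity formula. So does the theorem of Calabi \cite{Cal} and Cheng--Yau \cite{CY} that entire maximal graphs are hyperplanes. This leaves two basic questions open.
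\begin{itemize}
\item \emph{Is there a Schauder theory for \eqref{eq:BI}?} If $\kappa$ and $P$ are only H\"older continuous, the mean curvature is not even a measure. The nonuniformly elliptic Schauder theory of \cite{DM23} does not apply, since the ellipticity ratio $w_u^2$ blows up at finite gradient.
\item \emph{Does the theory survive a change of the integrand?} Other Lagrangians of Born--Infeld type appear for instance in \cite{DF,LZ}. In Euclidean space the integrand matters: the Bernstein theorem holds for all elliptic integrands if $m\le3$ \cite{Sim}, but fails for some if $m\ge4$ \cite{MY}.
\end{itemize}
We answer both questions affirmatively, in every dimension.

\subsection*{Main results}

For $p$ in the open unit ball $\B\subset\R^m$ let
\[
w(p)\doteq(1-|p|^2)^{-1/2},\qquad N(p)\doteq w(p)(1,p),\qquad g^{-1}(p)\doteq\id+w(p)^2\,p\otimes p .
\]
The map $N$ identifies $\B$ with the hyperbolic space $\HH^m$ of future unit time-like vectors. The hyperbolic metric is $w^2g^{-1}$, and $d$ denotes its distance. The maximal surface equation reads $g^{-1}(Du):D^2u=0$.

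\begin{dfn}
A field $a$ of symmetric matrices on $\B$ is \emph{of maximal surface type}, with constant $\Lambda\ge1$, if
\begin{equation}\label{eq:type}
\Lambda^{-1}g^{-1}(p)\le a(p)\le\Lambda g^{-1}(p),\qquad a(q)\le e^{\Lambda d(p,q)}a(p)\qquad\text{for all }p,q\in\B .
\end{equation}
A \emph{solution} is a weakly space-like viscosity solution of
\begin{equation}\label{eq:a}
a(Du):D^2u=0,
\end{equation}
where only test functions with $|D\varphi|<1$ are used. An \emph{elliptic integrand} is a function $F\in C^2(\B)\cap C(\overline\B)$ such that $w^{-1}D^2F$ is of maximal surface type.
\end{dfn}

Classical solutions of \eqref{eq:a} are solutions, and so are local minimisers of elliptic integrands.

\begin{ex}
The anisotropic area $\int\gamma(N)$ of a graph corresponds to $F=-\gamma\circ N/w$. This integrand is elliptic if $\gamma$ has bounded derivatives up to order three on $\HH^m$ and $\gamma\id-\nabla^2\gamma\ge c>0$. No symmetry and no closeness to $\gamma=1$ is required. The Euler--Lagrange equations of $-(1-|p|^2)^q$, $0<q<1$, and of $-\log(1-|p|^2)$ are also of maximal surface type.
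\end{ex}

\begin{introthm}\label{thm:A}
Let $u$ be a solution in $\Omega$ of an equation of maximal surface type with constant $\Lambda$.
\begin{enumerate}
\item Every light segment lies in a light chord. The set $\Omega\setminus K_u$ is open, and there $u$ is strictly space-like and of class $C^2$.
\item $u\in C^{1,1}_\loc(\Omega)$ and
\[
|D^2u(x)|\le\frac{C(m,\Lambda)}{\dist(x,\del\Omega)}\qquad\text{for a.e. }x\in\Omega .
\]
\end{enumerate}
In particular, every solution on the whole of $\R^m$ is affine.
\end{introthm}

The constant does not depend on the tilt. The solution $u=|x|$ on $\R^m\setminus\{0\}$ shows that the rate is optimal.

To treat rough coefficients we adapt Almgren's notion of almost minimiser \cite{Alm,Bom,Tam}. Euclidean balls are unsuitable for this, because the graph may be arbitrarily boosted. For $T\in\HH^m$ let $w_T$ be its time component and let $|X|_T^2\doteq\langle X,X\rangle+2\langle X,T\rangle^2$. The \emph{cell} of centre $X_0$, axis $T$ and radius $\varrho$ is $\{|X-X_0|_T<\varrho\}$. Its \emph{size} is $r\doteq\varrho w_T$. The cell is contained in the Euclidean ball of centre $X_0$ and radius $2r$.

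\begin{dfn}
Let $\omega\ge0$ be non-decreasing. A weakly space-like $u$ is an \emph{almost minimiser} in $\Omega$, with modulus $\omega$, if for every $x_0\in\Omega$ there is an elliptic integrand $F$ with constant $\Lambda$ such that
\begin{equation}\label{eq:almost}
\int_\Omega\big(F(Du)-F(Dv)\big)\,dx\le\omega(r)\,\varrho^m
\end{equation}
whenever $v$ is weakly space-like, $B_{2r}(x_0)\Subset\Omega$, and the graphs of $u$ and $v$ coincide outside a cell of centre $(u(x_0),x_0)$, radius $\varrho$ and size $r$.
\end{dfn}

We measure the distance of the graph from the light cone by
\[
\ell(x,R)\doteq\min_{|y-x|=R}\sqrt{R^2-(u(y)-u(x))^2}.
\]

\begin{introthm}\label{thm:B}
Let $u$ be an almost minimiser in $\Omega$.
\begin{enumerate}
\item If $\omega(0^+)=0$, every light segment lies in a light chord.
\item If $\omega(r)\le Ar^{2\alpha}$ with $0<\alpha<1$, then $u\in C^{1,\alpha}_\loc(\Omega)$. There are $R_0,C>0$, depending only on $m,\Lambda,\alpha,A$, such that for $R\le R_0$ and $B_{4R}(x)\Subset\Omega$
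\[
[Du]_{C^\alpha(B_{R/4}(x))}\le CR^{-\alpha},\qquad C^{-1}\frac{\ell(x,R)}R\le W_u(x)\le C\,\frac{\ell(x,R)}R .
\]
In particular $\{|Du|=1\}=K_u$.
\end{enumerate}
\end{introthm}

For instance, this applies to local minimisers of $\int F(x,Du)$ when each $F(x,\cdot)$ is elliptic with constant $\Lambda$ and $|F(x,p)-F(y,p)|\le C|x-y|^{2\alpha}\sqrt{1-|p|^2}$. For the Born--Infeld functional we obtain the optimal exponent. A \emph{local minimiser} is understood with respect to weakly space-like competitors that differ from it on a compact set.

\begin{introthm}\label{thm:C}
Let $0<\alpha<1$, $\kappa\ge\Lambda^{-1}$ and $[\kappa]_{C^\alpha}+[P]_{C^\alpha}\le\Lambda$ in $B_1$. Every local minimiser $u$ of $I$ in $B_1$ satisfies
\[
[Du]_{C^\alpha(B_{1/2})}\le C(m,\alpha,\Lambda).
\]
Every light segment lies in a light chord. In $B_1\setminus K_u$ the function $u$ is strictly space-like and weakly solves the equation in \eqref{eq:BI}.
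\end{introthm}

Functions of one variable show that $\alpha$ cannot be increased. A light chord in a bounded domain joins two boundary points. Hence $K_u=\varnothing$ for the Dirichlet problem whenever the boundary datum has an extension without light segments. Theorem~\ref{thm:C} covers $\rho\in L^q$ for $q>m$, measures with $|\rho|(B_s)\le Cs^{m-1+\alpha}$, and distributions that are not measures. It does not contain the endpoint results of \cite{DM}.

We finally return to the capillary problem.

\begin{introthm}\label{thm:D}
Let $\Omega$ be a bounded convex domain. Let $\kappa>0$, $1/\kappa$, $P$ and $\psi$ be bounded and measurable, with $\int_{\del\Omega}\psi=0$. Let $u$ minimise $I$ among weakly space-like functions.
\begin{enumerate}
\item $u$ weakly solves \eqref{eq:BI}. That is, $w_u\in L^1(\Omega)$ and
\[
\int_\Omega(\kappa w_uDu-P)\cdot D\eta\,dx+\int_{\del\Omega}\psi\eta=0\qquad\text{for all }\eta\in\operatorname{Lip}(\overline\Omega).
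\]
\item If $\kappa,P\in C(\overline\Omega)$, then $u$ has no light segments in $\Omega$.
\item If $\kappa,P\in C^\alpha(\overline\Omega)$, $0<\alpha<1$, then $u$ is strictly space-like and of class $C^{1,\alpha}_\loc(\Omega)$.
\end{enumerate}
\end{introthm}

The minimiser exists and is unique up to constants, by the direct method and strict convexity. We do not prove a bound for the tilt up to $\del\Omega$.

\subsection*{Strategy}

Anti-peeling follows from a radial barrier, as in \cite{BS}. For almost minimisers we use it variationally, following \cite{DM} and \cite{Man2}. The additional observation is that the competitor changes the graph inside a single cell.

The usual Bernstein-type gradient estimate is replaced by Lemma~\ref{lem:twopoint}: a solution that stays away from the light cone at one fixed scale does so at all smaller scales. We prove this by the doubling of variables of Ishii and Lions \cite{IL}, with a coupling adapted to the degeneracy of the equation.

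These two facts are qualitative, and Lorentz invariance makes them uniform. We boost and dilate the graph so that a point realising $\ell(x,R)$ lies at unit space-like distance. No limit of graphs normalised in this way contains a light segment through the origin. Hence the graph is flat in some cell of radius comparable to $\ell$ and size comparable to $R$ (Lemma~\ref{lem:flat}). In that cell the problem is uniformly elliptic, and a Campanato iteration applies. When we return to the original frame, the powers of $\ell$ and of the tilt cancel.

\section{Preliminaries from Lorentzian Geometry}

Points of $\R^{m,1}$ are written $X=(x^0,x)$, with $\langle X,X\rangle=|x|^2-(x^0)^2$. The letters $c,C$ denote positive constants depending only on $m$, $\Lambda$ and, where it appears, $\alpha$. We write $f\simeq g$ for $cf\le g\le Cf$.

\subsection{Change of frame}

A weakly space-like function on a convex set is $1$-Lipschitz. When working in a ball, we tacitly extend it to a $1$-Lipschitz function on $\R^m$. Its graph then meets every time-like line exactly once. So, in any orthonormal coordinates $(\hat x^0,\hat x)$ with time axis $T\in\HH^m$, it is again the graph of a $1$-Lipschitz function $\hat u$ on $\R^m$. We call such coordinates a \emph{frame with axis $T$}. For $T,T'\in\HH^m$ we have
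\[
w_{T'}\le e^{d(T,T')}w_T,\qquad|X|_{T'}\le e^{d(T,T')}|X|_T .
\]

\emph{The class of equations is invariant.} Identify $\xi\in\R^m$ with $(p\cdot\xi,\xi)\in N(p)^\perp=T_{N(p)}\HH^m$. The induced metric is $g=\id-p\otimes p$, and $a$ becomes a symmetric tensor field $\mathsf A$ on $\HH^m$. Equation \eqref{eq:a} says that $\mathsf A(N)$ is orthogonal to the second fundamental form $wD^2u$. The first condition in \eqref{eq:type} confines the eigenvalues of $\mathsf A$ to $[\Lambda^{-1},\Lambda]$.

For fixed $\xi$, the covariant derivative of the field $(p\cdot\xi,\xi)$ in the direction $\dot p$ is the tangential part of $(\dot p\cdot\xi)\del_0$. Its length is at most $w|\dot p\cdot\xi|\le|\dot N|\,|\xi|_g$. Therefore, up to a change of $\Lambda$, the second condition in \eqref{eq:type} says that $\nabla\mathsf A$ is bounded. After enlarging $\Lambda$ once, we may thus assume that \eqref{eq:type} holds \emph{in every frame}. Solutions remain solutions under changes of frame, dilations and $u\mapsto-u$.

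\emph{The class of integrands is invariant.} Extend $F$ to the future cone by $\Phi(\nu^0,\nu)\doteq\nu^0F(\nu/\nu^0)$. If $D^2F=wa$, the Hessian of $\Phi$ restricted to $T\HH^m$ is $\mathsf A$. Let $L$ be the Lorentz transformation to a new frame, and put $\hat F(\hat p)\doteq\Phi(L^{-1}(1,\hat p))$. Then $\hat F$ is elliptic. Moreover $L(1,Du)=J\,(1,D\hat u)$, where $J$ is the Jacobian of the bi-Lipschitz map $x\mapsto\hat x$ along the graph. Hence
\[
F(Du)\,dx=\hat F(D\hat u)\,d\hat x .
\]
In particular the area $W_u\,dx$ is invariant, and the part of a weakly space-like graph inside a cell of radius $\varrho$ has area at most $|B_\varrho|$.

\subsection{Solutions and almost minimisers}

We use three standard facts.

First, the fields satisfying \eqref{eq:type} form a compact family for locally uniform convergence. By the stability of viscosity solutions \cite{CIL}, a locally uniform limit of solutions, possibly of different equations, is a solution.

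Second, a solution with $|Du|\le1-\delta$ is classical and satisfies interior $C^{1,\gamma}$ and $C^{2,\gamma}$ estimates that depend on $\delta$. Indeed, we may modify $a$ for $|p|>1-\delta/2$ so that it is Lipschitz and uniformly elliptic. Then $u$ agrees, by comparison, with the classical solution of the Dirichlet problem in small balls \cite[Chapters 10, 13, 15]{GT}.

Third, let $F$ be elliptic, let $\zeta\doteq(u-b)_+$, and let $b$ be $C^2$ and strictly space-like near the support of $\zeta$. Then $v\doteq u-\zeta$ is weakly space-like, and by convexity
\begin{equation}\label{eq:convex}
\int_\Omega\big(F(Du)-F(Dv)\big)\ge\int_\Omega DF(Db)\cdot D\zeta=-\int_\Omega\zeta\,D^2F(Db):D^2b+\int_{\del\Omega}\zeta\,DF(Db)\cdot n .
\end{equation}
Applying this with $b$ a strict test function, lowered slightly, and arguing symmetrically from below, we see that local minimisers of $F$ are solutions.

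\begin{lem}\label{lem:approx}
Let $u$ be an almost minimiser. Take a frame with axis $T$ centred at $(u(x_0),x_0)$, and assume $B_{6\varrho w_T}(x_0)\Subset\Omega$. Then there is a solution $v$ in $B_\varrho$ such that
\begin{equation}\label{eq:approx}
\|\hat u-v\|_{L^2(B_\varrho)}\le C\varrho^{1+m/2}\,\omega(3\varrho w_T)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $v$ minimise $\int_{B_\varrho}\hat F(Dv)$ with the boundary values of $\hat u$. Both graphs over $B_\varrho$ lie in the cell of radius $3\varrho$. Since $D^2\hat F\ge\Lambda^{-1}\id$, comparing $v$ with $(\hat u+v)/2$ and using \eqref{eq:almost} gives
\[
\frac1{4\Lambda}\int_{B_\varrho}|D\hat u-Dv|^2\le\int_{B_\varrho}\big(\hat F(D\hat u)-\hat F(Dv)\big)\le\omega(3\varrho w_T)(3\varrho)^m .
\]
Now apply Poincar\'e's inequality.
\end{proof}

A solution trivially satisfies \eqref{eq:approx}, with $v=\hat u$. For solutions we set $\omega\doteq0$.

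\section{Extension of light segments}

Fix $k\doteq1+2m\Lambda^2$. For $r,\lambda>0$ consider the barrier
\[
b(x)\doteq|x|-\lambda^2r\Big(\frac{|x|^k}{r^k}-4^{-k}\Big).
\]

\begin{lem}\label{lem:barrier}
Let $\Omega$ be convex, $u$ weakly space-like and $|e|=1$. Assume that $te\in\Omega$ and $u(te)=t$ for $|t|<r$. Assume also that either $2re\notin\overline\Omega$ or $u(2re)<2r$. Let $\zeta\doteq(u-b)_+$ in $\Omega\cap B_{2r}$, and $\zeta\doteq0$ elsewhere. For all sufficiently small $\lambda$:
\begin{enumerate}
\item $\zeta$ is supported in $\{r/4\le|x|<2r\}$. There $b$ is strictly space-like, $w(Db)\ge c/\lambda$, and $a(Db):D^2b\le-1/(2r)$ for every $a$ satisfying \eqref{eq:type}.
\item $\int_\Omega\zeta\ge c(\lambda r)^{m+1}$.
\item The graphs of $u$ and $v\doteq u-\zeta$ coincide outside a cell centred at the origin, of radius $C\lambda r$ and size at most $Cr$.
\end{enumerate}
Consequently, for every elliptic integrand $F$,
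\begin{equation}\label{eq:gain}
\int_\Omega\big(F(Du)-F(Dv)\big)\ge c(\lambda r)^m+\int_{\del\Omega}\zeta\,DF(Db)\cdot n .
\end{equation}
\end{lem}

\begin{proof}
Write $x=te+y$ with $y\perp e$, and $s=|x|\le2r$. We have $u(x)\le-r+|x+re|$ and $|x+re|^2=(s+r)^2-2r(s-t)$. Therefore
\begin{equation}\label{eq:gap}
s-u(x)\ge\tfrac13(s-t).
\end{equation}

(i) By \eqref{eq:gap} and the assumption at $2re$, we have $u<|x|$ on $\overline\Omega\cap\del B_{2r}$. So $\zeta$ vanishes near this sphere if $\lambda$ is small. In $B_{r/4}$ we have $b\ge|x|\ge u$.

As a function of $s$, the barrier satisfies $1-b'=k\lambda^2(s/r)^{k-1}$ and $b''=-(k-1)(1-b')/s$. Also $w(Db)^{-2}\le2(1-b')$. This gives the bound on $w(Db)$, and
\[
a(Db):D^2b\le\Lambda^{-1}w^2b''+\Lambda\frac{m-1}s\le\frac1s\Big(-\frac{k-1}{2\Lambda}+\Lambda(m-1)\Big)\le-\frac1s .
\]

(ii) Let $r/2\le t\le3r/4$. Then $u(x)\ge r-|x-re|\ge t-2|y|^2/r$ and $s\le t+|y|^2/r$. Hence $\zeta\ge\lambda^2r(2^{-k}-4^{-k})-3|y|^2/r$. So $\zeta\ge c\lambda^2r$ for $|y|\le c\lambda r$, and this tube lies in $\Omega$ for small $\lambda$.

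(iii) Where $\zeta>0$ we have $s-u\le2^k\lambda^2r$. By \eqref{eq:gap}, $s-t\le C\lambda^2r$, so $|y|^2=(s-t)(s+t)\le C\lambda^2r^2$. Both $u$ and $b$ are then within $C\lambda^2r$ of $t$. Take $T\doteq\frac12\big(\lambda^{-1}(1,e)+\lambda(1,-e)\big)$. Then $w_T\le1/\lambda$ and
\[
|X|_T^2=|y|^2+\tfrac12\lambda^{-2}(x^0-t)^2+\tfrac12\lambda^2(x^0+t)^2 .
\]
This is at most $C\lambda^2r^2$ on both graphs over $\{\zeta>0\}$.

Finally, \eqref{eq:gain} follows from \eqref{eq:convex}, (i) and (ii), because $D^2F=wa$.
\end{proof}

\begin{prop}\label{prop:peel}
Let $u$ be a solution, or an almost minimiser with $\omega(0^+)=0$. Then every light segment lies in a light chord, and $K_u$ is closed in $\Omega$.
\end{prop}

\begin{proof}
Suppose that a light segment cannot be prolonged beyond an endpoint $x_1\in\Omega$. Replacing $u$ by $-u$ if necessary, we may assume that $u$ increases towards $x_1$, in the direction $e$. For small $r$, put the origin at $x_1-re$ and normalise $u(0)=0$. Lemma~\ref{lem:barrier} applies in a fixed ball around $x_1$, and there is no boundary term.

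If $u$ is a solution, $u-b$ has a positive interior maximum, which contradicts (i). If $u$ is an almost minimiser, \eqref{eq:gain}, (iii) and \eqref{eq:almost} give $c\le C\omega(Cr)$, which is false for small $r$.

If points of $K_u$ converge to $x\in\Omega$, their chords subconverge to a light segment through $x$. Hence $K_u$ is closed.
\end{proof}

\section{Gradient estimates}

\begin{lem}\label{lem:twopoint}
There is $h=h(m,\Lambda)\in(0,1/16]$ with the following property. Let $u$ be a solution in $B_1$ and $0<\delta\le1/2$. If
\[
u(x)-u(y)\le(1-\delta)h\qquad\text{whenever }x,y\in\overline B_1,\ |x-y|=h,
\]
then $|Du|\le1-\delta/8$ in $B_{1/4}$.
\end{lem}

\begin{proof}
Put $t\doteq|x-y|$, $z\doteq(x+y)/2$ and
\[
\Psi(x,y)\doteq t-\delta t\big(\tfrac14-|z|^2+\sqrt t\,\big).
\]
It suffices to show that $u(x)-u(y)\le\Psi(x,y)$ for all $x,y\in\overline B_1$ with $t\le h$, and then let $t\to0$. Suppose instead that the difference has a positive maximum at $(x,y)$.

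\emph{Step 1. The maximum point.} Clearly $t>0$. Since $\Psi\ge(1-\delta/2)t$, the hypothesis gives $t<h$. Since $u$ is $1$-Lipschitz, $\Psi<t$, that is, $\frac14-|z|^2+\sqrt t>0$. Thus $|z|^2<\frac12$, the points $x,y$ are interior, and
\[
\mu\doteq\tfrac14-|z|^2+\tfrac32\sqrt t\qquad\text{satisfies}\qquad\tfrac12\sqrt t<\mu<1 .
\]
Let $e\doteq(x-y)/t$ and $p_0\doteq(1-\delta\mu)e$. Then
\[
p_+\doteq D_x\Psi=p_0+\delta tz,\qquad p_-\doteq-D_y\Psi=p_0-\delta tz .
\]
Since $t\le2\sqrt t\,\mu\le\mu/2$, the segment from $p_-$ to $p_+$ lies in $\{|p|\le1-\delta\mu/2\}$. The hyperbolic length element is at most $w^2|dp|$, so $d(p_\pm,p_0)\le2t/\mu\le1$.

\emph{Step 2. The coupling.} Let $w_0\doteq w(p_0)$, so that $\frac1{2\mu}\le\delta w_0^2\le\frac1\mu$. Let $S\doteq g^{-1}(p_0)^{1/2}$. This matrix multiplies $e$ by $w_0$ and is the identity on $e^\perp$. By \eqref{eq:type} and Step 1, the matrices $A_\pm\doteq S^{-1}a(p_\pm)S^{-1}$ satisfy
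\[
2c_0\id\le A_\pm\le C\id,\qquad|A_+-A_-|\le Ct/\mu,
\]
for some $c_0=c_0(m,\Lambda)>0$. Hence $E_\pm\doteq(A_\pm-c_0\,e\otimes e)^{1/2}$ are bounded and satisfy $|E_+-E_-|\le Ct/\mu$. Given an orthonormal basis $e_1,\dots,e_m$, set
\[
\xi_0^\pm\doteq\pm\sqrt{c_0}\,w_0e,\qquad\xi_i^\pm\doteq SE_\pm e_i\quad(1\le i\le m).
\]
Then $a(p_\pm)=\sum_{i=0}^m\xi_i^\pm\otimes\xi_i^\pm$.

For every $\eps>0$, the theorem of sums \cite[Theorem 3.2]{CIL} gives matrices $Y_\pm$ with the following properties. The pairs $(p_+,Y_+)$ and $(p_-,Y_-)$ lie in the closed superjet of $u$ at $x$ and in the closed subjet of $u$ at $y$, respectively, and $\operatorname{diag}(Y_+,-Y_-)\le D^2\Psi+\eps(D^2\Psi)^2$. The equation gives $a(p_+):Y_+\ge0\ge a(p_-):Y_-$. Letting $\eps\to0$, we obtain
\begin{equation}\label{eq:sum}
0\le\sum_{i=0}^mD^2\Psi[\xi_i^+,\xi_i^-],
\end{equation}
where $D^2\Psi[\xi^+,\xi^-]$ is the second derivative in the direction $(\xi^+,\xi^-)$.

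\emph{Step 3. Conclusion.} Write $\xi^+-\xi^-=\tau e+\beta$ with $\beta\perp e$, and $\sigma\doteq(\xi^++\xi^-)/2$. Then
\[
D^2\Psi[\xi^+,\xi^-]=(1-\delta\mu)\frac{|\beta|^2}t-\frac{3\delta}{4\sqrt t}\,\tau^2+4\delta\tau\,z\cdot\sigma+2\delta t|\sigma|^2 .
\]
For $i=0$ we have $\beta=\sigma=0$ and $\tau^2=4c_0w_0^2$, so this term is at most $-c_0/(\mu\sqrt t)$. For $i\ge1$ we have
\[
|\beta|\le Ct/\mu,\qquad|\tau|\le Cw_0t/\mu,\qquad|\sigma|\le Cw_0,
\]
so each term is at most $Ct/\mu^2\le C\sqrt t/\mu$. Now \eqref{eq:sum} gives $c_0\le Ct\le Ch$, which is false if $h$ is small.
\end{proof}

\begin{cor}\label{cor:reg}
\begin{enumerate}
\item A solution $u$ is strictly space-like and of class $C^2$ in $\Omega\setminus K_u$.
\item There is $\theta_0=\theta_0(m,\Lambda)>0$ with the following property. If $v$ is a solution in $B_1$, $\pi$ is affine, $|D\pi|\le1/2$ and $\|v-\pi\|_{L^2(B_1)}\le\theta_0$, then
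\[
\|v-\pi\|_{C^2(B_{1/8})}\le C\|v-\pi\|_{L^2(B_1)} .
\]
\end{enumerate}
\end{cor}

\begin{proof}
(i) By Proposition~\ref{prop:peel}, each point of $\Omega\setminus K_u$ is the centre of a closed ball that contains no light segment. After rescaling, the hypothesis of Lemma~\ref{lem:twopoint} holds for some $\delta>0$, by compactness.

(ii) The function $v-\pi$ is $\frac32$-Lipschitz, so $|v-\pi|\le h/8$ if $\theta_0$ is small. Lemma~\ref{lem:twopoint} with $\delta=1/4$ gives $|Dv|\le31/32$ in $B_{1/4}$. In $B_{1/5}$, therefore, $v-\pi$ solves a linear uniformly elliptic equation whose coefficients $a(Dv)$ are bounded in $C^\gamma$. The local maximum principle and the Schauder estimates \cite[Theorems 9.20 and 6.2]{GT} conclude the proof.
\end{proof}

\section{Estimates in a boosted frame}

Throughout this section $u$ is a solution or an almost minimiser in $\Omega$, and $B_{3R}(x_0)\Subset\Omega$. We translate so that $x_0=0$ and $u(0)=0$, and write $\ell\doteq\ell(0,R)\in[0,R]$. All frames are centred at the origin unless stated otherwise.

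\begin{lem}\label{lem:flat}
For every $\eta>0$ there is $c_\eta=c_\eta(m,\Lambda)>0$ with the following property. If $\ell>0$ and $\omega(R)\le c_\eta$, then there are a frame with axis $T$ and a radius $\varrho$ such that
\begin{equation}\label{eq:flat}
\varrho\ge c_\eta\ell,\qquad w_T\ge c_\eta\frac R\ell,\qquad\varrho w_T\le\frac R{100},\qquad|\hat u|\le\eta\varrho\quad\text{in }B_{2\varrho}.
\end{equation}
\end{lem}

\begin{proof}
By scaling, $R=1$. Suppose that the statement fails for functions $u_j$ with $c_\eta=1/j$.

\emph{Step 1. Normalisation.} After a rotation, the minimum defining $\ell_j$ is attained at $e_1$. Let $\nu_j\doteq u_j(e_1)$, so that $\ell_j^2=1-\nu_j^2$. Introduce coordinates $(\tau,s,y)\in\R\times\R\times\R^{m-1}$ by
\[
x^0=\tau+\nu_js,\qquad x^1=s+\nu_j\tau,\qquad(x^2,\dots,x^m)=\ell_jy .
\]
This is a frame with axis $T_j=(1,\nu_je_1)/\ell_j$, dilated by $1/\ell_j$. In these coordinates the graph of $u_j$ becomes $\tau=\tilde u_j(s,y)$, with $\tilde u_j(0)=\tilde u_j(e_1)=0$, and $|x|^2$ becomes
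\[
Q_j\doteq(s+\nu_j\tau)^2+(1-\nu_j^2)|y|^2 .
\]
Along a subsequence, $\nu_j\to\nu\in[-1,1]$, $Q_j\to Q$, and $\tilde u_j\to\tilde u$ locally uniformly in $\R^m$. The graph $\tilde M$ of $\tilde u$ has two properties.
\begin{enumerate}[label=(\alph*)]
\item \emph{$\langle X,X\rangle\ge1$ on $\tilde M\cap\{Q>1\}$.} Indeed, the functions $|x|\pm u_j$ are non-negative and non-decreasing along rays from the origin. So $|x|^2-u_j^2\ge\ell_j^2$ for $|x|\ge1$.
\item \emph{$\tilde u$ is a solution near every point of $\tilde M\cap\{Q<4\}$.} Such a point is a limit of points of the graphs of $u_j$ over $B_2$. Apply \eqref{eq:approx} at these points, with axis $T_j$ and radius $\ell_j/10$. Since $\omega(1)\le1/j$, on a ball of radius $1/10$ the function $\tilde u$ is an $L^2$ limit of solutions. The limit is uniform, as all these functions are $1$-Lipschitz.
\end{enumerate}

\emph{Step 2. No light segment of $\tilde u$ contains the origin.} Suppose that one does, and let $V=(1,V')$, $|V'|=1$, be its null direction. By (b) and Proposition~\ref{prop:peel}, $\tau V\in\tilde M$ whenever $\tau^2Q(V)<4$. If $Q(V)>0$, this contradicts (a). If $Q(V)=0$, then $|\nu|=1$, $V'=-\nu e_1$, and the whole line $\R V$ lies in $\tilde M$. Hence $\tilde u(e_1)=-\nu\ne0$, again a contradiction.

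\emph{Step 3. Conclusion.} By Corollary~\ref{cor:reg}(i), $\tilde u$ is strictly space-like near the origin. Apply a fixed boost, of rapidity $d_*$, that makes its tangent plane at the origin horizontal. Then choose $\varrho_*\le e^{-d_*}/100$ such that the new graph function is at most $\eta\varrho_*/2$ in absolute value on $B_{2\varrho_*}$. For large $j$, the same holds for $\tilde u_j$ with the bound $\eta\varrho_*$. The corresponding axis $T_j'$ satisfies $e^{-d_*}\le\ell_jw_{T_j'}\le e^{d_*}$. So \eqref{eq:flat} holds for $u_j$ with $\varrho=\varrho_*\ell_j$ and a constant independent of $j$, a contradiction.
\end{proof}

From now on we assume one of the following, where $\eps=\eps(m,\Lambda,\alpha)>0$ is fixed in the next proof:
\begin{equation}\label{eq:cases}
\begin{aligned}
&u\text{ is a solution and }\alpha=1;\quad\text{or}\\
&u\text{ is an almost minimiser, }0<\alpha<1,\text{ and }\omega(r)\le\eps(r/R)^{2\alpha}\text{ for }r\le R .
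\end{aligned}
\end{equation}

\begin{lem}\label{lem:camp}
If $\ell>0$, the graph has a space-like tangent plane at the origin, and its unit normal $N$ satisfies $w_N\simeq R/\ell$. In a frame with axis $N$, the graph function $\bar u$ satisfies
\begin{equation}\label{eq:boosted}
|\bar u(\bar x)|\le C\ell^{-\alpha}|\bar x|^{1+\alpha}\qquad\text{for all }\bar x\in\R^m .
\end{equation}
\end{lem}

\begin{proof}
Take the frame of Lemma~\ref{lem:flat}, with $\eta$ to be chosen. We claim that
\begin{equation}\label{eq:claim}
|D\hat u|\le\tfrac12\quad\text{in }B_{\varrho/8},\qquad[D\hat u]_{C^\alpha(B_{\varrho/8})}\le C\varrho^{-\alpha}.
\end{equation}
Dilate so that $\varrho=1$. For a solution, \eqref{eq:claim} is Corollary~\ref{cor:reg}(ii) with $\pi=0$ and $\eta$ small.

For an almost minimiser, fix $y\in B_1$. By the third inequality in \eqref{eq:flat}, Lemma~\ref{lem:approx} applies at $(\hat u(y),y)$ with every radius $r\le1$. It gives a solution $v_r$ in $B_r(y)$ such that
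\[
\|\hat u-v_r\|_{L^2(B_r(y))}\le C\sqrt\eps\,r^{1+m/2+\alpha}.
\]
Let $r_i\doteq\vartheta^i$, with $\vartheta\le1/8$, and let $\theta\le\theta_0/2$. We construct affine functions $\pi_i$ such that
\[
|D\pi_i|\le\tfrac12,\qquad\mathcal E_i\doteq r_i^{-1-m/2}\|\hat u-\pi_i\|_{L^2(B_{r_i}(y))}\le\theta r_i^\alpha .
\]
For $i=0$ take $\pi_0=0$, with $\eta$ small in terms of $\theta$. Given $\pi_i$, let $\pi_{i+1}$ be the first-order Taylor polynomial of $v_{r_i}$ at $y$. If $C\sqrt\eps\le\theta$, the rescaled form of Corollary~\ref{cor:reg}(ii) applies to $v_{r_i}$ and $\pi_i$, and gives
\[
|D\pi_{i+1}-D\pi_i|\le C\theta r_i^\alpha,\qquad\mathcal E_{i+1}\le\big(C\vartheta\theta+C\vartheta^{-1-m/2}\sqrt\eps\,\big)r_i^\alpha .
\]
First choose $\vartheta$ with $C\vartheta\le\vartheta^\alpha/2$. Then choose $\theta$ with $C\theta\sum_ir_i^\alpha\le1/2$, and then $\eta$. Finally choose $\eps\le c_\eta$ so small that the induction closes. Since $y$ is arbitrary, Campanato's characterisation of $C^{1,\alpha}$ gives \eqref{eq:claim}.

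Now that $\eta$ is fixed, \eqref{eq:flat} gives $\varrho\simeq\ell$ and $w_T\simeq R/\ell$. By \eqref{eq:claim}, $d(N,T)\le C$. Hence $w_N\simeq R/\ell$ and $|X|_N\simeq|X|_T$. Again by \eqref{eq:claim},
\[
|\langle X,N\rangle|\le C\varrho^{-\alpha}|X|_T^{1+\alpha}
\]
at the points $X$ of the graph with $|\hat x|\le\varrho/8$. At all other points this is trivial, since $|\langle X,N\rangle|\le C|X|_T$. As $|X|_N\simeq|\bar x|$ on the graph, \eqref{eq:boosted} follows.
\end{proof}

We now return to the original frame.

\begin{prop}\label{prop:taylor}
Under \eqref{eq:cases}, $u$ is differentiable at the origin, $W_u(0)\simeq\ell/R$, and
\begin{equation}\label{eq:taylor}
|u(x)-Du(0)\cdot x|\le CR^{-\alpha}|x|^{1+\alpha}\qquad\text{for }|x|\le R .
\end{equation}
\end{prop}

\begin{proof}
Assume first that $\ell>0$. Write $N=w_N(1,p)$ with $p=|p|e$, $|e|=1$, and put $G(x)\doteq u(x)-p\cdot x$. Denote by $\parallel$ and $\perp$ the components along $e$ and orthogonal to $e$. Along the graph, the boost to the frame with axis $N$ reads
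\begin{equation}\label{eq:boost}
\bar u=w_NG,\qquad\bar x_\parallel=\frac{x_\parallel}{w_N}-|p|\,\bar u,\qquad\bar x_\perp=x_\perp .
\end{equation}
By \eqref{eq:boosted} there is $c_1>0$ such that $|\bar u|\le|\bar x|/2$ for $|\bar x|\le c_1\ell$.

\emph{The range $|x|<c_1\ell/2$.} For $|\bar x|\le c_1\ell$, \eqref{eq:boost} gives $|\bar x|\le|x|+|\bar u|$, and so $|\bar x|\le2|x|$. By connectedness, every $x$ in the present range corresponds to a point with $|\bar x|<c_1\ell$. Therefore
\[
|G(x)|\le\frac C{w_N}\,\ell^{-\alpha}|x|^{1+\alpha}\le C\,\frac{\ell^{1-\alpha}}R\,|x|^{1+\alpha}\le CR^{-\alpha}|x|^{1+\alpha}.
\]
In particular $Du(0)=p$ and $W_u(0)=1/w_N\simeq\ell/R$.

\emph{The range $|x|\ge c_1\ell/2$.} By \eqref{eq:boost}, the points $\bar x=\pm c_1\ell e$ correspond to $x=\pm t_\pm e$, where $t_\pm\simeq\ell w_N\simeq R$. At these points $|G|\le C\ell/w_N\le C\ell^2/R$. Also $1-|p|\le w_N^{-2}\le C\ell^2/R^2$. Hence
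\begin{equation}\label{eq:pinch}
|u(\pm t_\pm e)\mp t_\pm|\le C\ell^2/R .
\end{equation}
Since $u$ is $1$-Lipschitz,
\[
u(t_+e)-|x-t_+e|\le u(x)\le u(-t_-e)+|x+t_-e| .
\]
For $|x|\le\frac12\min t_\pm$, this and \eqref{eq:pinch} give $|u(x)-e\cdot x|\le C(\ell^2+|x|^2)/R$. So $|G(x)|\le C|x|^2/R$. For larger $|x|$ the same bound follows from $|G|\le2|x|$. This proves \eqref{eq:taylor}.

If $\ell=0$, the origin lies on a light chord, by Proposition~\ref{prop:peel}. Then \eqref{eq:pinch} holds for a suitable $e$, with $t_\pm=R$ and zero right-hand side. The last argument gives \eqref{eq:taylor}, with $Du(0)=e$.
\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorems \ref{thm:A} and \ref{thm:B}}

Part (i) of both theorems follows from Proposition~\ref{prop:peel} and Corollary~\ref{cor:reg}(i).

Let $B_{4R}(x)\Subset\Omega$. In Theorem~\ref{thm:B} assume also $R\le R_0$, where $AR_0^{2\alpha}=\eps$. Then \eqref{eq:cases} holds, and Proposition~\ref{prop:taylor} applies at every point of $B_R(x)$. A Taylor estimate \eqref{eq:taylor} that is uniform in the base point implies
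\[
[Du]_{C^\alpha(B_{R/4}(x))}\le CR^{-\alpha}.
\]
The proposition also gives $W_u(x)\simeq\ell(x,R)/R$. By part (i), $\ell(x,R)=0$ exactly when $x\in K_u$. This proves Theorem~\ref{thm:B}.

For solutions, $\alpha=1$ and $R$ is unrestricted. This gives Theorem~\ref{thm:A}(ii). If $\Omega=\R^m$, letting $R\to\infty$ gives $D^2u=0$. \qed

\subsection{Proof of Theorem \ref{thm:C}}

Let $\omega_0$ be a modulus of continuity of the pair $(\kappa,P)$, and assume $\kappa\ge\Lambda^{-1}$. The next lemma gains a square, which is what makes the exponent optimal.

\begin{lem}\label{lem:BI}
Let $\Omega$ be convex and let $u,v$ be weakly space-like. Suppose that their graphs coincide outside a cell of centre $(u(x_0),x_0)$, radius $\varrho$ and size $r$, and that $I(u)\le I\big(\frac{u+v}2\big)$. Then
\[
\int_\Omega(W_v-W_u)\le C\omega_0(2r)^2\varrho^m+\Lambda\big(\|\psi\|_\infty+|P(x_0)|\big)\int_{\del\Omega}|u-v| .
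\]
\end{lem}

\begin{proof}
Let $z\doteq(u+v)/2$ and $\mathcal D\doteq W_z-\frac12(W_u+W_v)\ge0$. The vectors $(Du,W_u)$ and $(Dv,W_v)$ have unit length. By the parallelogram law, their distance $\Delta$ satisfies
\[
\Delta^2=4W_z^2-(W_u+W_v)^2\le8W_z\mathcal D .
\]
By hypothesis,
\[
I(v)-I(u)\ge I(v)+I(u)-2I(z)=2\int_\Omega\kappa\mathcal D .
\]
The set $U\doteq\{u\ne v\}$ lies in $B_{2r}(x_0)$. Freezing $\kappa$ and $P$ at $x_0$ in $I(v)-I(u)$, we obtain
\[
\kappa(x_0)\int_\Omega(W_v-W_u)\le\int_U\big(\omega_0(2r)\Delta-2\kappa\mathcal D\big)+\int_{\del\Omega}\big(\psi-P(x_0)\cdot n\big)(v-u).
\]
By Young's inequality, the first integrand on the right is at most $\omega_0(2r)^2W_z/\kappa$. The cell is convex, so it contains the graph of $z$ over $U$. Hence $\int_UW_z\le|B_\varrho|$.
\end{proof}

For cells with $B_{2r}(x_0)\Subset\Omega$ there is no boundary term. So a local minimiser of $I$ is an almost minimiser, with $F=-\sqrt{1-|p|^2}$ and $\omega(r)=C\omega_0(2r)^2$. In Theorem~\ref{thm:C} this gives $\omega(r)\le Cr^{2\alpha}$, and we apply Theorem~\ref{thm:B} and a covering argument. Where $u$ is strictly space-like, all small compactly supported Lipschitz variations are admissible. So the equation holds weakly in $B_1\setminus K_u$. \qed

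\subsection{Proof of Theorem \ref{thm:D}}

Here the constants may depend on $\Omega$ and on the data.

\emph{Step 1. Absence of light segments.} Let $\kappa,P$ be continuous and suppose that $u$ has a light segment. By Lemma~\ref{lem:BI} and Proposition~\ref{prop:peel}, it extends to a chord. Let $e$ be the direction in which $u$ increases along the chord, and let $x_1\in\del\Omega$ be its upper endpoint. For small $r$, put the origin at $x_1-re$ and normalise $u(0)=0$. By convexity $2re\notin\overline\Omega$, so Lemma~\ref{lem:barrier} applies.

On $\del\Omega$ we have $x\cdot n\ge d_0\doteq\dist(0,\del\Omega)>0$. Hence $w(Db)Db\cdot n\ge cd_0/(\lambda r)$ on $\del\Omega\cap\{\zeta>0\}$. Combining \eqref{eq:gain}, for $F=-\sqrt{1-|p|^2}$, with Lemma~\ref{lem:BI} gives
\[
c(\lambda r)^m+\frac{cd_0}{\lambda r}\int_{\del\Omega}\zeta\le C\omega_0(Cr)^2(\lambda r)^m+C\int_{\del\Omega}\zeta .
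\]
This is false if we choose first $r$ and then $\lambda$ small. So (ii) holds, and (iii) follows from Theorem~\ref{thm:C}.

\emph{Step 2. A uniformly space-like competitor.} We turn to (i). From $I(u)\le I((1-s)u)$ we get $\int_\Omega\kappa\,(W_{(1-s)u}-W_u)\le Cs$. Fatou's lemma then gives $w_u\in L^1(\Omega)$.

For $0<s<1$ consider the inf-convolution, familiar from optimal transport,
\[
v\doteq\min_{y\in\overline\Omega}f_y,\qquad f_y(x)\doteq u(y)+(1-s)|x-y| .
\]
Put $\zeta\doteq u-v$ and $U\doteq\{\zeta>0\}$. Then $|Dv|\le1-s$, with equality a.e. in $U$, and $0\le\zeta\le Cs$. We claim that
\begin{equation}\label{eq:super}
\int_\Omega Dv\cdot D\zeta\ge-(m-1)s|U| .
\end{equation}
Each $f_y$ satisfies
\[
\div Df_y\le\frac{m-1}{|x-y|},\qquad u-f_y\le s|x-y|,
\]
and, by convexity, $Df_y\cdot n\ge0$ on $\del\Omega$. Let $v_j$ be the minimum of the $f_y$ over the first $j$ points of a dense sequence, so that $v_j\to v$ uniformly. Fix $\tau>0$, put $\varphi\doteq(\zeta-\tau)_+$, and take $j$ so large that $v_j\le v+\tau$. Wherever $v_j=f_y$ we have $\varphi\le s|x-y|$. A minimum of finitely many supersolutions of a Neumann problem is a weak supersolution. Hence $\int_\Omega Dv_j\cdot D\varphi\ge-(m-1)s|U|$. Letting $j\to\infty$ and then $\tau\to0$ proves \eqref{eq:super}.

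In $U$ we have $2Dv\cdot D\zeta=W_v^2-W_u^2-|D\zeta|^2$ and $W_v^2\le2s$. So \eqref{eq:super} gives
\begin{equation}\label{eq:L2}
\int_U\big(W_u^2+|D\zeta|^2\big)\le2ms|U| .
\end{equation}
By H\"older's inequality $|U|^3\le\int_UW_u^2\,\big(\int_Uw_u\big)^2$, and therefore $|U|\le C\sqrt s\int_Uw_u$. Since $w_u\in L^1$, this shows first that $|U|\to0$, and then that $|U|=o(\sqrt s)$ as $s\to0$. By the $W^{1,1}$ trace inequality and \eqref{eq:L2},
\begin{equation}\label{eq:os}
I(v)-I(u)\le C\int_U\big(W_u+|D\zeta|+\zeta\big)\le C\sqrt s\,|U|=o(s).
\end{equation}

\emph{Step 3. The equation.} Let $\eta$ be Lipschitz with $|D\eta|\le1/2$. Then $v+s\eta$ is weakly space-like, so by minimality and \eqref{eq:os}
\[
\int_\Omega\Big(\kappa\,\frac{W_v-W_{v+s\eta}}s-P\cdot D\eta\Big)+\int_{\del\Omega}\psi\eta=\frac{I(v+s\eta)-I(v)}s\ge-o(1).
\]
Since $1-|Dv|\ge s$, the difference quotient is bounded by $Cw_v$. The set $U$ thus contributes at most $C|U|/\sqrt s=o(1)$. Outside $U$ we have $Dv=Du$ a.e., and dominated convergence applies. We obtain
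\[
\int_\Omega(\kappa w_uDu-P)\cdot D\eta+\int_{\del\Omega}\psi\eta\ge0 .
\]
Replacing $\eta$ by $-\eta$ gives equality, which proves (i). \qed

\end{document}
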